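\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[left=2.5cm, right=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hs}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[Galerkin solutions are suitable]{Galerkin solutions of the classical and fractional Navier-Stokes equations are suitable}
\author{Claude}
\date{Autonomous unpublished manuscript}

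\begin{abstract}
We prove that every limit of the spectral Galerkin method for the three-dimensional Navier-Stokes equations satisfies the local energy inequality. On $\R^3$ and $\T^3$, with the Fourier modes in a ball, this holds for every order of dissipation $\alpha\in(\frac34,\frac54)$. For the classical equations it also holds in the interior of every smooth bounded domain, with the no-slip condition and the eigenfunctions of the Stokes operator. The initial datum is only assumed to have finite energy, and no regularization is added to the scheme. In particular, the Caffarelli-Kohn-Nirenberg theorem applies to these solutions.
\end{abstract}
\maketitle

\textbf{Keywords:} Navier-Stokes equations, fractional dissipation, Galerkin method, suitable weak solutions, partial regularity.

\textbf{Mathematics Subject Classification:} 35Q30, 76D05, 35B65, 65M70.

\section{Introduction}

We study the three-dimensional Navier-Stokes system with dissipation of order $\alpha$,
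\begin{equation}\label{eq:NS}
\begin{cases}
\partial_t u+(u\cdot\nabla)u+\nabla p=-(-\Delta)^\alpha u\\
\dv u=0\,,
\end{cases}
\end{equation}
starting from a divergence-free $u_0\in L^2$. The energy is invariant under the scaling of \eqref{eq:NS} when $\alpha=\frac54$, and from this order on smooth data have global smooth solutions \cite{Lions}. Colombo and Haffter \cite{CH} showed that this persists on an explicit interval of orders below $\frac54$, which depends on the size of the datum. For a fixed order $\alpha<\frac54$ and arbitrary data, the main space-time regularity results are partial. They are due to Scheffer \cite{Scheffer} and Caffarelli, Kohn and Nirenberg \cite{CKN} for $\alpha=1$, to Tang and Yu \cite{TY} for $\frac34<\alpha<1$, and to Colombo, De Lellis and Massaccesi \cite{CDM} for $1<\alpha<\frac54$. All of them concern \emph{suitable} weak solutions, that is, those which satisfy the local energy inequality.

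The textbook construction of weak solutions is the Galerkin method, introduced in this context by Hopf \cite{Hopf}. Whether its spectral version produces suitable solutions is a long-standing question, see \cite{G1,G2,BCI,BS}. We answer it in the affirmative. Below, a \emph{Galerkin solution} is the limit of any convergent subsequence of the approximations defined in Section~\ref{sec:prelim}.

\begin{theorem}[Suitability below the critical order]\label{thm:main1}
Let $\frac34<\alpha<\frac54$, let $X=\R^3$ or $X=\T^3$, and let $u_0\in L^2(X)$ be divergence-free. Every Galerkin solution of \eqref{eq:NS} obtained from the Fourier truncations $\{|\xi|\le N\}$ is a suitable weak solution in $X\times(0,\infty)$.
\end{theorem}

The range $\alpha>\frac34$ is the one in which the energy gives compactness in $L^3_{loc}$, and in which suitable solutions are constructed in \cite{TY,CDM}. For the classical equations we can also treat physical boundaries.

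\begin{theorem}\label{thm:main2}
Let $\alpha=1$, let $\Omega\subset\R^3$ be a bounded domain with $C^\infty$ boundary, and let $u_0\in L^2_\sigma(\Omega)$. Every Galerkin solution of \eqref{eq:NS} with the no-slip condition, obtained from the eigenfunctions of the Stokes operator, is a suitable weak solution in $\Omega\times(0,\infty)$.
\end{theorem}

Let $\mathrm{Sing}(u)$ be the set of interior points with $t>0$ near which $u$ is not essentially bounded. Let $\mathcal P^s$ be the parabolic Hausdorff measure built on the cylinders $B_r\times(t-r^{2\alpha},t)$.

\begin{corollary}\label{cor:partial}
Every Galerkin solution satisfies $\mathcal P^{5-4\alpha}(\mathrm{Sing}(u))=0$ in the following cases: on $\R^3$ for $\frac34<\alpha<\frac54$, and on $\T^3$ or $\Omega$ for $\alpha=1$.
\end{corollary}

The closest earlier results are those of Guermond \cite{G1,G2}. He proved suitability for Galerkin spaces with a discrete commutator property, such as finite elements. Spectral spaces do not have this property. For the Fourier method, Biryuk, Craig and Ibrahim \cite{BCI} gave a conditional result, and Berselli and Spirito \cite{BS} obtained suitability after adding a Voigt regularization. To our knowledge, no unconditional result was available for the classical equations and the unmodified spectral scheme.

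The question also arises in the fractional theory. In the proof of \cite[Proposition 5.1]{CH}, a decay estimate stated for the Galerkin solution \cite{JY} has to be transferred to Leray's regularization \cite{Leray} in order to use partial regularity. Jiu and Wang \cite{JW} point out that, for $\alpha\ne1$, even the strong energy inequality is unclear for Galerkin limits on $\R^3$. Theorem~\ref{thm:main1} settles both points for $\alpha>\frac34$. For $\alpha>1$, a bound on the spatial singular set at blow-up times was obtained without suitability in \cite{Oz}.

We describe the idea. The projection onto the frequencies $|\xi|\le N$ is nonlocal, and it leaves a defect in the local energy balance. Only the shell $|\xi|=N+O(1)$ contributes to this defect. Counting the modes in the shell gives the bound $O(N^{2-2\alpha})$, which is useless for $\alpha\le1$. To gain more we use three facts. The nonlinear term is controlled in $L^1_x$. The spherical means of $|\widehat G|^2$ are Lipschitz in the radius when $G\in L^1$. Finally, \emph{below} the cutoff the nonlinear term equals $-(\partial_t+(-\Delta)^\alpha)u_N$, so its time averages are small there. This smallness passes to the shell, and the defect becomes $O(N^{3/2-2\alpha}\log N)$. In a domain, the second fact is replaced by a new estimate for spectral clusters of the Stokes operator, valid up to the boundary.

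Section~\ref{sec:prelim} fixes the definitions. Section~\ref{sec:flat} estimates the defect on $\R^3$ and $\T^3$. Section~\ref{sec:clusters} is devoted to the Stokes clusters, and Section~\ref{sec:domain} uses them to estimate the defect in $\Omega$. The main theorems are deduced in Section~\ref{sec:proofs}.

We do not decide whether the interval of orders in \cite{CH} can be chosen independently of the datum, nor whether every Leray-Hopf solution is suitable. Theorem~\ref{thm:main2} concerns test functions supported in the interior. The curvature of the sphere is used in an essential way, and the cubic truncation $\{|\xi|_\infty\le N\}$ with $\alpha\le1$ is not covered.

\section{Preliminaries}\label{sec:prelim}

\subsection{Galerkin solutions}
On $X=\R^3$ or $X=\T^3=\R^3/2\pi\mathbb Z^3$ we set $\Lambda=(-\Delta)^{1/2}$. In $\Omega$ we set $\Lambda=A^{1/2}$, where $A=-\mathbb P\Delta$ is the Stokes operator and $\mathbb P$ is the Leray projection. We write $\Pi_I=\mathbf 1_I(\Lambda)$. In $\Omega$, let $(e_k)$ be an orthonormal basis of $L^2_\sigma$ with $Ae_k=\lambda_k^2e_k$ and $\lambda_1\le\lambda_2\le\dots$. Then $\Pi_IG=\sum_{\lambda_k\in I}\ip{G}{e_k}e_k$, which makes sense for every $G\in L^1$ if $I$ is bounded.

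On $X$ we put $P_N=\Pi_{[0,N]}$. In $\Omega$, $P_N$ is the projection onto the span of $e_1,\dots,e_n$, with $N=\lambda_n$. We only use that $P_N$ commutes with $A$ and that $\Pi_{[0,N)}\le P_N\le\Pi_{[0,N]}$. The Galerkin approximation is the solution $u_N=P_Nu_N$ of
\begin{equation}\label{eq:gal}
\partial_tu_N+\Lambda^{2\alpha}u_N+P_N\mathbb PF_N=0\,,\qquad F_N=(u_N\cdot\nabla)u_N\,,\qquad u_N(0)=P_Nu_0\,.
\end{equation}
It is global and smooth, and it satisfies
\begin{equation}\label{eq:energy}
\frac12\norm{u_N(t)}_{L^2}^2+\int_0^t\norm{\Lambda^\alpha u_N}_{L^2}^2\,\mathrm d\tau\le\frac12\norm{u_0}_{L^2}^2\,.
\end{equation}
Hence $u_N$ is bounded in $L^{2+4\alpha/3}_{t,x}$ on bounded time intervals, and $2+\frac{4\alpha}3>3$. By the usual compactness argument, every sequence $N\to\infty$ has a subsequence along which
\begin{equation}\label{eq:conv}
u_N(t)\rightharpoonup u(t)\text{ in }L^2\text{ for all }t,\qquad \Lambda^\alpha u_N\rightharpoonup\Lambda^\alpha u\text{ in }L^2_{t,x}\,,\qquad u_N\to u\text{ in }L^3_{loc}\,.
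\end{equation}
The limit $u$ is a weak solution of \eqref{eq:NS}, and we call it a Galerkin solution. On $X$ its pressure is $p=R_iR_j(u_iu_j)$, where $R_i$ are the Riesz transforms. In $\Omega$, every weak solution in the energy class has a pressure $p\in L^{5/3}(\Omega\times(t_1,t_2))$ for all $0<t_1<t_2$, by a theorem of Sohr and von Wahl \cite{SvW}.

\subsection{Suitable weak solutions}
A Leray-Hopf solution is a weak solution in the energy class which satisfies the energy inequality on $[s,t]$ for $s=0$ and almost every $s>0$, and for all $t>s$.

\begin{definition}
A Leray-Hopf solution $(u,p)$ is suitable if, for every smooth $\phi\ge0$ with compact support in $X\times(0,\infty)$, respectively in $\Omega\times(0,\infty)$,
\begin{equation}\label{eq:LEI}
\int\mathcal D_\phi(u)\,\mathrm dt\le\iint\frac{|u|^2}2\partial_t\phi+\Big(\frac{|u|^2}2+p\Big)u\cdot\nabla\phi\,.
\end{equation}
Here $\mathcal D_\phi(u)=\ip{\Lambda^\alpha u}{\Lambda^\alpha(\phi u)}$ on $X$, and $\mathcal D_\phi(u)=\int\phi|\nabla u|^2-\frac12|u|^2\Delta\phi$ when $\alpha=1$.
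\end{definition}

The two expressions agree on $X$ for $\alpha=1$. In \cite{TY,CDM} the inequality is written through an extension of $u$ to $\R^4_+$. After an integration by parts, the terms containing the extension add up to $\mathcal D_\phi(u)$, where $\phi$ is the trace of the test function. The version of \eqref{eq:LEI} with a terminal time follows by cutting off in time.

\subsection{Estimates for the Stokes system}
Let $\Omega_N=N\Omega$ and $\Hs=\{x_3>0\}$, with Stokes operators $A_N$ and $A_\Hs$. The following standard estimates \cite[Chapter IV]{Galdi} hold uniformly for large $N$. First, in $\Omega_N$ and in $\Hs$,
\begin{equation}\label{eq:H2}
\norm v_{C^{1/2}}\le C\norm v_{H^2}\le C\norm{(1+A_N)v}_{L^2}\,,
\end{equation}
with $A_\Hs$ in place of $A_N$ in the second case. Next, for concentric balls $B_1\subset B_2$ of radii $1$ and $2$,
\begin{equation}\label{eq:local}
\norm v_{H^{k+2}(B_1\cap\Omega_N)}\le C_k\big(\norm{A_Nv}_{H^k(B_2\cap\Omega_N)}+\norm v_{L^2(B_2\cap\Omega_N)}\big)\,.
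\end{equation}
We also use a consequence of the resolvent estimate of Farwig and Sohr \cite{FS}. If $h\in H^1(\Hs)$ has compact support in $\overline\Hs$ and zero mean, there is $z\in H^2\cap H^1_0(\Hs)$ with
\begin{equation}\label{eq:FS}
\dv z=h\,,\qquad\norm z_{H^2}\le C\Big(\norm h_{H^1}+\sup\Big\{\int_\Hs h\varphi:\ \varphi\in L^6(\Hs),\ \norm{\nabla\varphi}_{L^2}\le1\Big\}\Big)\,.
\end{equation}
Finally, the divergence-free fields in $C_c^\infty(\Hs)$ are dense among those in $H^1_0(\Hs)$ \cite[Chapter III]{Galdi}.

\section{The local energy defect for $\alpha>\frac34$}\label{sec:flat}

In this section we work on $X$.

\begin{prop}\label{prop:flat}
Let $\frac34<\alpha<\frac54$ and $\phi\in C_c^\infty(X\times(0,\infty))$. For $N\ge64$ the defect
\[
\mathcal R_N(\phi):=\iint(1-P_N)\mathbb PF_N\cdot\phi u_N
\]
satisfies $|\mathcal R_N(\phi)|\le CN^{3/2-2\alpha}\log N$, where $C$ depends only on $\alpha$, $\phi$ and $\norm{u_0}_{L^2}$.
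\end{prop}

\subsection{An inequality at the edge of the spectrum}
The next lemma controls a function on both sides of the cutoff by its part below the cutoff. It is a quantitative form of the continuity of the spectral density of $-\Delta$, which is familiar from scattering theory.

\begin{lemma}\label{lem:edge}
Let $8\le J\le N/4$ and $|\mu-N|\le J$. For every $G\in L^1(X)$,
\begin{align}
\norm{\Pi_{[\mu-1,\mu+1]}G}_{L^2}^2&\le CJ^{-1}\norm{\Pi_{[N-2J,N-J]}G}_{L^2}^2+CNJ\norm G_{L^1}^2\,,\label{eq:edge}\\
\norm{\Pi_{[\mu-1,\mu+1]}G}_{L^2}^2&\le CN^2\norm G_{L^1}^2\,.\label{eq:count}
\end{align}
\end{lemma}
\begin{proof}
Fix $m\in C_c^\infty((-2,2))$ with $0\le m\le1$ and $m=1$ on $[-1,1]$, and set $h(\mu)=\ip{m(\Lambda-\mu)G}{G}$. On $\R^3$ the kernel of $m(\Lambda-\mu)$ is
\[
k_\mu(x)=\frac1{2\pi^2}\int m(s)(\mu+s)\frac{\sin((\mu+s)|x|)}{|x|}\,\mathrm ds\,,
\]
and therefore
\[
\partial_\mu k_\mu(x)=\frac1{2\pi^2}\int m(s)\Big[\frac{\sin((\mu+s)|x|)}{|x|}+(\mu+s)\cos((\mu+s)|x|)\Big]\mathrm ds\,.
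\]
Let $\mu\in[N/2,2N]$. We estimate directly for $|x|\le1$ and integrate by parts in $s$ for $|x|\ge1$. This gives
\[
|k_\mu(x)|+N|\partial_\mu k_\mu(x)|\le CN^2(1+|x|)^{-4}\,.
\]
The kernel on $\T^3$ is the periodization of $k_\mu$. In both cases we obtain $h\le CN^2\norm G_{L^1}^2$ and $|h'|\le CN\norm G_{L^1}^2$. The first bound is \eqref{eq:count}.

The integral of $h$ over $[N-2J+2,N-J-2]$ is at most $4\norm{\Pi_{[N-2J,N-J]}G}_{L^2}^2$. This interval has length at least $J/2$ and lies within distance $3J$ of $\mu$. Comparing $h(\mu)$ with the average of $h$ over it gives \eqref{eq:edge}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
In this proof $\norm\cdot$ is the norm of $L^2(\R;L^2(X))$. Take $\vartheta\in C_c^\infty((0,\infty))$ equal to $1$ on the time support of $\phi$. Take also a radial $\beta\in C_c^\infty(\{\frac14<|\xi|<4\})$ equal to $1$ for $\frac12\le|\xi|\le2$. Set
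\[
v=\vartheta\,\Pi_{[N/2,N]}u_N\,,\qquad G=\vartheta\,\beta(\Lambda/N)\,\mathbb P\dv(u_N\otimes u_N)\,.
\]
The kernel of $\beta(\Lambda/N)\mathbb P\dv$ has $L^1$ norm at most $CN$. This operator annihilates the product of two factors with frequencies at most $N/8$. Thus $\norm{G(t)}_{L^1}\le CN\norm{u_N}_{L^2}\norm{\Pi_{(N/8,N]}u_N}_{L^2}$. By \eqref{eq:gal} and \eqref{eq:energy},
\begin{equation}\label{eq:vG}
(\partial_t+\Lambda^{2\alpha})v=-\Pi_{[N/2,N]}G+g\,,\qquad\norm v\le CN^{-\alpha},\quad\norm G_{L^2_tL^1_x}\le CN^{1-\alpha},\quad\norm g\le C\,,
\end{equation}
where $g=\vartheta'\Pi_{[N/2,N]}u_N$.

We expand $\phi$ in space-time Fourier modes. Since $\widehat\phi$ decays rapidly, it suffices to show that
\begin{equation}\label{eq:mode}
\Big|\iint\vartheta(1-P_N)\mathbb PF_N\cdot e^{i(\eta\cdot x+\tau t)}\vartheta u_N\Big|\le CK^4N^{3/2-2\alpha}\log N\,,\qquad K:=8+|\eta|+|\tau|\,.
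\end{equation}
By Bernstein's inequality the left-hand side is at most $CN^{5/2}$, which proves \eqref{eq:mode} if $K\ge N/8$. Assume $K<N/8$ and put $\Pi=\Pi_{[N-K,N+K]}$. One factor has frequencies above $N$ and the other below $N$. Hence the integral equals
\[
\iint(1-P_N)\Pi G\cdot e^{i(\eta\cdot x+\tau t)}\,\Pi v\,.
\]

Let $(\Delta_\sigma)$ be a Littlewood-Paley decomposition in time, with $\sigma\in\{2^jN^{2\alpha}:j\ge0\}$. The first block contains all the time frequencies below $N^{2\alpha}$. The operators $\Delta_\sigma$ are uniformly bounded on $L^2_tL^1_x$. By \eqref{eq:vG},
\[
\norm{\Pi_{[N/2,N]}\Delta_\sigma G}\le C\sigma\norm v+C\norm g\le C\sigma N^{-\alpha}\,.
\]
Suppose that $\sigma\le N^{5/2}/4$. We apply \eqref{eq:edge} at each time to the $O(K)$ shells that cover the range of $\Pi$, with $J=\max\{K,\sigma N^{-3/2}\}$. Since $\sigma\ge N^{2\alpha}\ge N^{3/2}$, we get
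\[
\norm{\Pi\Delta_\sigma G}^2\le CK\big(J^{-1}\sigma^2N^{-2\alpha}+JN^{3-2\alpha}\big)\le CK^2\sigma N^{3/2-2\alpha}\,.
\]
For larger $\sigma$ we use \eqref{eq:count} instead. In all cases
\[
\norm{\Pi\Delta_\sigma G}\le Ca_\sigma\,,\qquad\text{where }a_\sigma^2:=K^2N^{3/2-2\alpha}\min\{\sigma,N^{5/2}\}\ge1\,.
\]
The symbol of $\partial_t+\Lambda^{2\alpha}$ has modulus at least $c\sigma$ on the spectrum of $\Delta_\sigma v$. So \eqref{eq:vG} also gives $\norm{\Pi\Delta_\sigma v}\le Ca_\sigma/\sigma$. Since $|\tau|\le N^{2\alpha}$, only blocks of comparable frequency interact. The integral is therefore bounded by
\[
C\sum_\sigma\frac{a_\sigma^2}\sigma\le CK^2N^{3/2-2\alpha}\log N\,.\qedhere
\]
\end{proof}

\section{Spectral clusters of the Stokes operator}\label{sec:clusters}

We now prove the counterpart of Lemma~\ref{lem:edge} in $\Omega$.

\begin{prop}\label{prop:edge}
\begin{enumerate}[i)]
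\item For $\mu\ge1$ and $G\in L^1(\Omega)$, we have $\norm{\Pi_{[\mu,\mu+1]}G}_{L^2}\le C\mu\norm G_{L^1}$.
\item For every $K\ge1$ and $\eps>0$ there is $N_0$ such that, for all $N\ge N_0$ and $G\in L^1(\Omega)$,
\[
\norm{\Pi_{[N-K,N+K]}G}_{L^2}\le\eps\big(\norm{\Pi_{[N/2,N)}G}_{L^2}+N\norm G_{L^1}\big)\,.
\]
\end{enumerate}
\end{prop}

For the Dirichlet Laplacian, i) is due to Grieser \cite{Grieser}. Because of the pressure, we argue with multipliers of Rellich-Morawetz type, in the spirit of \cite{PV}, and then use concentration-compactness \cite{PLL}.

We rescale to $\Omega_N$. Throughout this section $K$ is fixed, $N$ is large, and constants may depend on $K$ and $\Omega$. We call a real field $w$ a \emph{cluster} if
\[
w=\mathbf 1_{[1-K/N,1+K/N]}(A_N^{1/2})\,w\,,\qquad\norm w_{L^2(\Omega_N)}^2\le N\,.
\]
A cluster is smooth, divergence-free and zero on $\partial\Omega_N$. It solves
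\begin{equation}\label{eq:cluster}
-\Delta w+\nabla q=w+r\,,\qquad r=(A_N-1)w\,,\qquad\int q=0\,.
\end{equation}
Both $A_Nw$ and $Nr$ are bounded multiples of clusters. Fix $d_1\in C^\infty(\overline\Omega)$, positive in $\Omega$ and equal to the distance from $\partial\Omega$ near the boundary. Set $d(x)=Nd_1(x/N)$.

\subsection{Local bounds}

\begin{lemma}\label{lem:morrey}
Every cluster satisfies, for all $y\in\R^3$, $\rho\ge1$ and $k\ge0$,
\begin{gather}
\int_{\partial\Omega_N}|\nabla w|^2+\int_{\Omega_N}\frac{q^2}{|x-y|}\le C\,,\label{eq:trace}\\
\frac1\rho\int_{B_\rho(y)\cap\Omega_N}|\nabla^kw|^2+\int_{\Omega_N}\frac{|\nabla^kw|^2}{(1+d)^4}+\norm{\nabla^kw}_{L^\infty}^2\le C_k\,.\label{eq:morrey}
\end{gather}
\end{lemma}
\begin{proof}
Let $a$ be smooth, with $|\nabla a|+|\nabla^2a|\le C$. We multiply \eqref{eq:cluster} by $Mw=\nabla a\cdot\nabla w+\frac12(\Delta a)w$. We have $\int w\cdot Mw=0$ and $|\int r\cdot Mw|\le C$. On the boundary, $n\cdot\partial_nw=\dv w=0$. Integrating by parts, we find
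\begin{equation}\label{eq:mult}
\int\partial_{ij}a\,\partial_iw\cdot\partial_jw-\frac14\Delta^2a\,|w|^2=\frac12\int_{\partial\Omega_N}\partial_na\,|\nabla w|^2+\int q\Big(\partial_{ij}a\,\partial_iw_j+\frac12w\cdot\nabla\Delta a\Big)+O(1)\,.
\end{equation}

\emph{Step 1: the boundary and the pressure.} Let $b=\norm{\nabla w}_{L^2(\partial\Omega_N)}$. The function $q$ is harmonic. Its normal derivative $-n\cdot\curl\curl w$ is the surface divergence of a tangential field of length at most $C|\nabla w|$.

Hence $\pi(x)=N^2q(Nx)$ solves a Neumann problem in $\Omega$ whose datum has norm at most $CNb$ in $H^{-1}(\partial\Omega)$. By elliptic theory, $\pi$ is bounded by $CNb$ in $L^2(\partial\Omega)$, in $L^2$ of each nearby parallel surface, and in $H^{1/2}(\Omega)$. We apply Hardy's inequality $\int_\Omega\pi^2/|x-y|\le C\norm\pi_{H^{1/2}}^2$ and scale back. The result is
\begin{equation}\label{eq:q}
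\frac1N\int q^2+\int\frac{q^2}{|x-y|}+\int\frac{q^2}{(1+d)^2}\le Cb^2\,.
\end{equation}
Now take $a=-d$ in \eqref{eq:mult}. Its derivatives of order two to four are $O(1/N)$, and $\norm w_{H^1}^2\le CN$. So $b^2\le C+Cb$, which proves \eqref{eq:trace}.

\emph{Step 2: balls.} Let $\mathcal M$ be the supremum of $\rho^{-1}\int_{B_\rho(y)}|w|^2$ over $y$ and $\rho\ge1$, which is finite. Take $a=(\rho^2+|x-y|^2)^{1/2}$. Then
\[
\nabla^2a\ge\rho^2a^{-3}\,\mathrm{Id}\,,\qquad\Delta a\le3/a\,,\qquad|\nabla\Delta a|\le Ca^{-2}\,,\qquad\Delta^2a\le0\,.
\]
By Cauchy-Schwarz, $|\partial_{ij}a\,\partial_iw_j|^2\le\Delta a\;\partial_{ij}a\,\partial_iw\cdot\partial_jw$. Since $\int q^2/a\le C$, the corresponding term in \eqref{eq:mult} can be absorbed. The other pressure term is at most $C(\int|w|^2a^{-3})^{1/2}\le C\mathcal M^{1/2}$. We obtain
\[
\rho^{-1}\int_{B_\rho(y)}|\nabla w|^2\le C(1+\mathcal M^{1/2})\,.
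\]
Testing \eqref{eq:cluster} with $\chi^2w$, where $\chi$ is a cutoff between $B_\rho(y)$ and $B_{2\rho}(y)$, gives
\[
\int_{B_\rho(y)}|w|^2\le C\int_{B_{2\rho}(y)}|\nabla w|^2+\rho^{-2}q^2+|r|^2\le C\rho(1+\mathcal M^{1/2})\,.
\]
Therefore $\mathcal M\le C$.

\emph{Step 3: the boundary layer.} Take $a=-\log(1+d)$. On the collar $\mathcal C=\{d<cN\}$, with $c$ small, we have up to errors $O(1/N)$
\[
\nabla^2a=\frac{\nabla d\otimes\nabla d}{(1+d)^2}\,,\qquad\nabla\Delta a=-\frac{2\nabla d}{(1+d)^3}\,,\qquad\Delta^2a=\frac6{(1+d)^4}\,.
\]
Outside $\mathcal C$ these three quantities are $O(1/N)$. Let
\[
I=\int_{\mathcal C}\frac{|(\nabla d\cdot\nabla)w|^2}{(1+d)^2}\,,\qquad I'=\int_{\mathcal C}\frac{|w|^2}{(1+d)^4}\,.
\]
From \eqref{eq:mult} and \eqref{eq:q} we get $I-\frac32I'\le C+C(I+I')^{1/2}$. On each normal segment, Hardy's inequality
\[
\int_0^L\frac{|f'|^2}{(1+s)^2}\ge\frac94\int_0^L\frac{|f|^2}{(1+s)^4}
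\]
holds for $f(0)=0$. The Jacobian of the normal coordinates is $1+O(c)$, so $I\ge2I'$ if $c$ is small. Hence $I'\le C$. The contribution of $\Omega_N\setminus\mathcal C$ is $O(N^{-3})$.

We have bounded the two integrals in \eqref{eq:morrey} for $k=0$. Since $A_Nw$ is a bounded multiple of a cluster, the general case follows from \eqref{eq:local} by induction. The $L^\infty$ bounds follow by Sobolev embedding on unit balls.
\end{proof}

\subsection{Interior and boundary contributions}
Set $\Pi_*=\mathbf 1_{[1/2,1)}(A_N^{1/2})$. In the next two lemmas $w$ is a cluster, and $G$ is a real field on $\Omega_N$ with
\begin{equation}\label{eq:G}
\norm G_{L^1}\le1\,,\qquad\norm{\Pi_*G}_{L^2}\le N^{-1/2}\,.
\end{equation}
Let $(\chi_Q)$ be a Whitney partition of unity of $\Omega_N$. The cubes $Q$ have dyadic sides $\ell_Q$ comparable to their distance from the boundary. We choose enlarged cubes $Q^*$ with the same property and with bounded overlap. We also choose $\tilde\chi_Q\in C_c^\infty(Q^*)$ equal to $1$ on the support of $\chi_Q$. All these cutoffs have derivatives of order $k$ bounded by $C_k\ell_Q^{-k}$. We put $\eta_R=\sum_{\ell_Q\ge R}\chi_Q$.

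\begin{lemma}\label{lem:int}
For $R\ge64$, we have $|\ip G{\eta_Rw}|\le CR^{-1/4}$.
\end{lemma}
\begin{proof}
Let $\omega=\curl w$. Then $w=\curl\omega+\nabla q-r$ and $(\Delta+1)\omega=-\curl r$. By Lemma~\ref{lem:morrey}, $|\omega|\le C$ and $|r|\le C/N$. Since $q$ is harmonic, \eqref{eq:trace} gives $|\nabla q|\le C\ell_Q^{-2}$ on the support of $\chi_Q$. Therefore
\begin{equation}\label{eq:curl}
\eta_Rw=\sum_{\ell_Q\ge R}\curl(\chi_Q\omega)+O(R^{-1})\qquad\text{in }L^\infty\,.
\end{equation}
Set $e_Q=\norm\omega_{H^2(Q^*)}^2+N^2\norm{\curl r}_{H^1(Q^*)}^2$. By \eqref{eq:morrey} and \eqref{eq:local},
\begin{equation}\label{eq:eQ}
e_Q\le C\ell_Q\,,\qquad\sum_Qe_Q\le CN\,,\qquad\sum_{\ell_Q=\ell}e_Q\le C\ell^4\,.
\end{equation}

Fix $Q$, write $\ell=\ell_Q$, and regard $v=\chi_Q\omega$ as a function on $\R^3$. It satisfies
\begin{equation}\label{eq:quasi}
\norm v_{L^2}+\ell\norm{(\Delta+1)v}_{H^1}\le Ce_Q^{1/2}\,.
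\end{equation}
Let $E$ be the Fourier projection onto $\{1-2\ell^{-1/2}\le|\xi|\le1-\ell^{-1/2}\}$, and let $H\in L^1(\R^3)$. We apply \eqref{eq:edge} to $H(\ell\,\cdot)$, with $N=\ell$ and $J=\ell^{1/2}$. It shows that, on each shell of width $1/\ell$ within distance $\ell^{-1/2}$ of the unit sphere,
\[
\int|\widehat H|^2\le C\big(\ell^{-1/2}\norm{EH}_{L^2}^2+\ell^{-3/2}\norm H_{L^1}^2\big)\,.
\]
Away from these shells we use $|\widehat H|\le\norm H_{L^1}$. Together with \eqref{eq:quasi} this yields
\[
|\ip Hv|^2\le Ce_Q\int\frac{|\widehat H|^2\,\mathrm d\xi}{1+\ell^2(|\xi|^2-1)^2}\le Ce_Q\big(\ell^{-1/2}\norm{EH}_{L^2}^2+\ell^{-3/2}\norm H_{L^1}^2\big)\,.
\]
By the Hahn-Banach theorem, $v=v_Q'+v_Q''$ with
\[
\norm{v_Q'}_{L^\infty}\le C\ell^{-3/4}e_Q^{1/2}\le C\ell^{-1/4}\,,\qquad v_Q''=Ev_Q''\,,\qquad\norm{v_Q''}_{L^2}\le C\ell^{-1/4}e_Q^{1/2}\,.
\]
We also have $\norm{\nabla v_Q'}_{L^\infty}\le C\ell^{-1/4}$. For frequencies $|\xi|\le4$ this follows from Bernstein's inequality. For $|\xi|\ge2$ the functions $v_Q'$ and $v$ have the same Fourier transform, and this part has $H^3$ norm at most $C\ell^{-1/2}$ by \eqref{eq:quasi}.

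Since $v=\tilde\chi_Qv$, we deduce from \eqref{eq:curl} that
\[
\eta_Rw=\psi+O(R^{-1/4})\ \text{ in }L^\infty\,,\qquad\psi=\sum_{\ell_Q\ge R}\curl(\tilde\chi_Qv_Q'')\,,\qquad\norm\psi_{L^2}\le CR^{-1/4}N^{1/2}\,.
\]
By \eqref{eq:G}, $|\ip G{\Pi_*\psi}|\le CR^{-1/4}$. It remains to prove that $\norm{(1-\Pi_*)\psi}_{L^\infty}\le CR^{-1}$.

For each $\ell$, split the annulus defining $E$ into at most $\ell$ shells of width at most $1/\ell$, with radii $\mu_j$. Let $v''_{Q,j}$ be the corresponding pieces of $v''_Q$, and let $\psi_{\ell,j}=\sum_{\ell_Q=\ell}\curl(\tilde\chi_Qv_{Q,j}'')$. This field is smooth, divergence-free and compactly supported, and $A_N$ acts on such fields as $-\Delta$. Each application of $\Delta+\mu_j^2$ gains a factor $C/\ell$, either from the spectrum of $v''_{Q,j}$ or from a derivative of the cutoff. By \eqref{eq:eQ},
\[
\norm{(A_N-\mu_j^2)^8\psi_{\ell,j}}_{L^2}\le C\ell^{-8}\ell^2\,.
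\]
For $\lambda\ge0$ outside $[\frac12,1)$ we have $|\lambda^2-\mu_j^2|\ge c\,\ell^{-1/2}(1+\lambda^2)$. So \eqref{eq:H2} gives $\norm{(1-\Pi_*)\psi_{\ell,j}}_{L^\infty}\le C\ell^{-2}$. We conclude by summing over $j$ and over dyadic $\ell\ge R$.
\end{proof}

Near the boundary we argue by compactness. Consider sequences $N\to\infty$, $w_N$, $G_N$ as above, and points $y_N\in\partial\Omega_N$. We move $y_N$ to the origin and rotate, so that $\Omega_N$ converges to $\Hs$, and we extend all fields by zero. By Lemma~\ref{lem:morrey}, along a subsequence $w_N\to W$ locally uniformly, while $G_N\rightharpoonup\gamma$ and $|G_N|\rightharpoonup\nu$ as measures.

\begin{lemma}\label{lem:bdry}
We have $\int W\cdot\mathrm d\gamma=0$.
\end{lemma}
\begin{proof}
We first claim that
\begin{equation}\label{eq:orth}
\int f(A_\Hs)\psi\cdot\mathrm d\gamma=0\qquad\text{for all }f\in C_c((\tfrac14,1))\text{ and }\psi\in L^2_\sigma(\Hs)\,.
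\end{equation}
Regard $B_N=(1+A_N)^{-1}\mathbb P$ and $B=(1+A_\Hs)^{-1}\mathbb P$ as self-adjoint contractions on $L^2(\R^3)$. Weak limits in $H^1$ of divergence-free fields of $H^1_0(\Omega_N)$ are divergence-free fields of $H^1_0(\Hs)$. Conversely, compactly supported fields are dense in the latter space and are admissible in $\Omega_N$ for large $N$. The variational formulation then shows that $B_N\to B$ strongly.

Consequently $f(A_N)\mathbb P\psi\to f(A_\Hs)\psi$ in $L^2(\R^3)$. By \eqref{eq:H2} the convergence is uniform, and the limit is continuous and vanishes at infinity. Since $|\ip{G_N}{f(A_N)\mathbb P\psi}|\le CN^{-1/2}$ by \eqref{eq:G}, the claim follows.

The limit $W$ is divergence-free, vanishes on $\partial\Hs$ and solves $-\Delta W+\nabla q=W$ for some $q$. It inherits \eqref{eq:trace} and the bounds on balls and in $L^\infty$ from \eqref{eq:morrey}. Fix $\theta\in(\frac34,1)$. The dilations $W_\theta(x)=W(\theta x)$ and $q_\theta(x)=\theta q(\theta x)$ solve
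\[
-\Delta W_\theta+\nabla q_\theta=\theta^2W_\theta\,.
\]
Let $\chi$ be a radial cutoff between $B_L$ and $B_{2L}$, where $L\ge1$. The function $h=\dv(\chi W_\theta)=\nabla\chi\cdot W_\theta$ has zero mean, and $\norm h_{H^1}\le CL^{-1/2}$. For $\varphi$ as in \eqref{eq:FS}, we use the equation and the fact that $\partial_n\chi=0$ on $\partial\Hs$ to write
\[
\theta^2\int_\Hs h\varphi=\int_\Hs\nabla(\varphi\nabla\chi):\nabla W_\theta-q_\theta\dv(\varphi\nabla\chi)-\int_{\partial\Hs}\varphi\,\nabla\chi\cdot\partial_nW_\theta\,.
\]
By the Sobolev and trace inequalities, $\norm{\nabla(\varphi\nabla\chi)}_{L^2}\le CL^{-1}$ and $\norm{\varphi\nabla\chi}_{L^2(\partial\Hs)}\le CL^{-1/2}$. The norms of $\nabla W_\theta$ and $q_\theta$ in $L^2(B_{2L})$ are $O(L^{1/2})$, and $\partial_nW_\theta\in L^2(\partial\Hs)$. So the right-hand side is $O(L^{-1/2})$.

By \eqref{eq:FS} there is $z\in H^2\cap H^1_0$ with $\dv z=h$ and $\norm z_{H^2}\le CL^{-1/2}$. The field $\psi=\chi W_\theta-z$ lies in the domain of $A_\Hs$, and
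\[
(A_\Hs-\theta^2)\psi=\mathbb P\big(q_\theta\nabla\chi-2\nabla\chi\cdot\nabla W_\theta-(\Delta\chi)W_\theta+\Delta z+\theta^2z\big)=O(L^{-1/2})\quad\text{in }L^2\,.
\]
Choose $f\in C_c((\frac14,1))$ equal to $1$ near $\theta^2$. By \eqref{eq:H2},
\[
\norm{\chi W_\theta-f(A_\Hs)\psi}_{L^\infty}\le C_\theta L^{-1/2}\,.
\]
Hence \eqref{eq:orth} gives $|\int\chi W_\theta\cdot\mathrm d\gamma|\le C_\theta L^{-1/2}$. The measure $\gamma$ is finite, and $W$ is bounded and continuous. We can therefore let $L\to\infty$ and then $\theta\to1$ by dominated convergence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:edge}]
Let $\bar w$ be a unit vector in the range of $\Pi_{[N-K,N+K]}$. Then $w(x)=N^{-1}\bar w(x/N)$ is a cluster, so $\norm{\bar w}_{L^\infty}\le CN$ by Lemma~\ref{lem:morrey}. This gives i) by duality for large $\mu$. Bounded values of $\mu$ involve only finitely many eigenfunctions.

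Suppose that ii) fails for some $K$ and $\eps$. Along a sequence $N\to\infty$ we then find unit vectors $\bar w_N$ as above and real fields $\bar G_N$ with
\[
\norm{\Pi_{[N/2,N)}\bar G_N}_{L^2}+N\norm{\bar G_N}_{L^1}=1\,,\qquad\ip{\bar G_N}{\bar w_N}\ge\eps\,.
\]
The fields $G_N(x)=N^{-2}\bar G_N(x/N)$ satisfy \eqref{eq:G}, and $\ip{G_N}{w_N}\ge\eps$.

By \eqref{eq:morrey}, $w_N$ is uniformly Lipschitz and bounded in $L^2(\{d\le j\})$ for each $j\in\mathbb N$. So the set $\{d\le j,\ |w_N|>1/j\}$ is covered by at most $C_j$ balls of radius $C_j$ centred on $\partial\Omega_N$. We pass to a diagonal subsequence along which the distances between all these centres converge in $[0,\infty]$. From each group of centres at bounded distance we keep one.

This gives at most countably many sequences $y_N^i\in\partial\Omega_N$, whose mutual distances diverge, with the following property. For every $j$ there are $n$ and $\rho_0$ such that
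\[
\{d\le j,\ |w_N|>1/j\}\subset\bigcup_{i\le n}B_{\rho_0}(y_N^i)\qquad\text{for large }N\,.
\]
We may assume that the limits $W^i,\gamma^i,\nu^i$ exist for every $i$. Then $\sum_i\nu^i(\R^3)\le1$.

The function $1-\eta_R$ vanishes for $d\ge CR$, and $\eta_R$ vanishes for $d\le R/C$. Take $j\ge CR$, and $\rho\ge\rho_0$ such that $\nu^i(\partial B_\rho)=0$ for all $i$. The balls $B_\rho(y_N^i)$, $i\le n$, are eventually disjoint. Thus
\[
\limsup_{N\to\infty}|\ip{G_N}{(1-\eta_R)w_N}|\le\frac1j+\sum_{i\le n}\Big|\int_{B_\rho}W^i\cdot\mathrm d\gamma^i\Big|+C\sum_i\nu^i(\{x_3\ge R/C\})\,.
\]
By Lemma~\ref{lem:bdry}, the first sum tends to $0$ as $\rho\to\infty$. We then let $j\to\infty$ and add Lemma~\ref{lem:int}, to obtain
\[
\eps\le CR^{-1/4}+C\sum_i\nu^i(\{x_3\ge R/C\})\,.
\]
The right-hand side tends to $0$ as $R\to\infty$, which is a contradiction.
\end{proof}

\section{The local energy defect in a bounded domain}\label{sec:domain}

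Let $\alpha=1$ and $\phi\in C_c^\infty(\Omega\times(0,\infty))$. To avoid estimating the approximate pressures, we replace $\phi u_N$ by a divergence-free field with compact support. The idea of removing the pressure through the curl appears for instance in \cite{CLM}. Choose $\chi\in C_c^\infty(\Omega)$ equal to $1$ near the spatial support of $\phi$. With $(-\Delta)^{-1}$ the Newtonian potential, set
\[
T_\phi=\curl B_\phi\curl\,,\qquad B_\phi=\tfrac12\big(\phi(-\Delta)^{-1}\chi+\chi(-\Delta)^{-1}\phi\big)\,.
\]
For each $t$, this is a symmetric pseudodifferential operator of order $0$ whose kernel is compactly supported in $\Omega\times\Omega$. It annihilates gradients and takes values in divergence-free fields. If $\dv v=0$, then $\curl\curl v=-\Delta v$, and so
\begin{equation}\label{eq:S}
T_\phi v=\phi v+S_\phi v\,,\qquad S_\phi=\big(B_\phi(-\Delta)-\phi\big)+[\curl,B_\phi]\curl\,.
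\end{equation}
The operator $S_\phi$ has order $-1$ and a compactly supported kernel.

\begin{prop}\label{prop:domain}
The defect $\mathcal R_N(\phi):=\int\ip{F_N}{(1-P_N)T_\phi u_N}\,\mathrm dt$ tends to $0$ as $N\to\infty$.
\end{prop}
\begin{proof}
We write $T=T_\phi$, and $\norm\cdot$ is the norm of $L^2(\R;L^2(\Omega))$. By \eqref{eq:energy}, $\norm{F_N}_{L^2_tL^1_x}\le C$. Proposition~\ref{prop:edge} i) gives, for $\mu,\delta\ge1$,
\begin{equation}\label{eq:band}
\norm{\Pi_{[\mu,\mu+\delta]}F_N}\le C(\mu+\delta)\delta^{1/2}\,.
\end{equation}

\emph{Step 1: reduction to the edge.} For $v$ in the domain of $A$ we have $[A,T]v=[-\Delta,T]v$. Hence $[A,T]A^{-1/2}$ is bounded on $L^2_\sigma$, uniformly in time. Let $0<a<b$ and $Y=\Pi_{[b,\infty)}TA^{-1/2}\Pi_{[0,a]}$. Then $AY-YA$ has operator norm at most $C$, so that $b^2\norm Y_{op}\le C+a^2\norm Y_{op}$. Consequently
\begin{equation}\label{eq:gap}
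\norm{\Pi_{[b,\infty)}T\,\Pi_{[0,a]}u_N}\le\frac C{b^2-a^2}\,.
\end{equation}
Fix $K\ge1$, put $\Pi=\Pi_{[N-K,N+K]}$, and decompose
\[
(1-P_N)Tu_N=\Pi_{(N+K,\infty)}Tu_N+(1-P_N)\Pi T\,\Pi_{[0,N-K)}u_N+(1-P_N)\Pi T\,\Pi u_N\,.
\]
We split the first term into the bands $(N+\delta,N+2\delta]$, with $\delta=2^jK$. By \eqref{eq:band} and \eqref{eq:gap}, each band contributes at most $C\delta^{-1/2}$ to the defect. In the same way the second term contributes at most $CK^{-1/2}$. Let $\vartheta\in C_c^\infty((0,\infty))$ equal $1$ on the time support of $\phi$. For $N\ge2K$ we have shown that
\begin{equation}\label{eq:reduce}
|\mathcal R_N(\phi)|\le CK^{-1/2}+CK^{1/2}N\norm{\vartheta\,\Pi u_N}\,,
\end{equation}
with $C$ independent of $K$.

\emph{Step 2: the dissipation at the edge vanishes.} We show that $N\norm{\vartheta\,\Pi u_N}\to0$ for fixed $K$. By \eqref{eq:reduce}, this completes the proof. Set $v=\vartheta\,\Pi_{[N/2,N]}u_N$ and $G=\vartheta F_N$. Then
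\begin{equation}\label{eq:v}
(\partial_t+A)v=-P_N\Pi_{[N/2,N]}G+g\,,\qquad\norm v\le C/N\,,\qquad\norm g\le C\,.
\end{equation}
For $M\ge1$, let $\mathcal J$ be a mollification in time at scale $(MN^2)^{-1}$. By \eqref{eq:band} and \eqref{eq:v}, $\norm{\partial_t\Pi v}\le C_KN$. Therefore
\[
N\norm{\Pi(v-\mathcal Jv)}\le C_K/M\,.
\]
On the other hand, \eqref{eq:v} gives $\norm{\Pi_{[N/2,N)}\mathcal JG}\le CMN$, and we also have $\norm{\mathcal JG}_{L^2_tL^1_x}\le C$. We apply Proposition~\ref{prop:edge} ii) at each time, and find that $\norm{\Pi\mathcal JG}=o(N)$ for fixed $K$ and $M$. Using \eqref{eq:v} once more,
\[
N\norm{\Pi\mathcal Jv}\le CN^{-1}\big(\norm{\Pi\mathcal JG}+\norm g\big)\to0\,.
\]
Thus $\limsup_NN\norm{\Pi v}\le C_K/M$, and $M$ is arbitrary.
\end{proof}

\section{Suitability and partial regularity}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Let $p_N=R_iR_j(u_{N,i}u_{N,j})$. By \eqref{eq:gal}, the pair $(u_N,p_N)$ solves \eqref{eq:NS} with the force $(1-P_N)\mathbb PF_N$. Multiplying by $\phi u_N$, where $\phi\ge0$, we get
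\[
\int\mathcal D_\phi(u_N)\,\mathrm dt=\iint\frac{|u_N|^2}2\partial_t\phi+\Big(\frac{|u_N|^2}2+p_N\Big)u_N\cdot\nabla\phi+\mathcal R_N(\phi)\,.
\]
The last term tends to $0$ by Proposition~\ref{prop:flat}, because $\alpha>\frac34$. The pressures converge weakly to $p$ in $L^{3/2}$ on bounded time intervals. So the integral on the right converges, by \eqref{eq:conv}.

On the left we write
\[
\mathcal D_\phi(u_N)=\int\phi|\Lambda^\alpha u_N|^2+\ip{\Lambda^\alpha u_N}{[\Lambda^\alpha,\phi]u_N}\,.
\]
The commutator has the Fourier kernel $\widehat\phi(\xi-\eta)(|\xi|^\alpha-|\eta|^\alpha)$, up to a constant. Its restriction to $\{|\eta|\le R\}$ is Hilbert-Schmidt on $L^2$. The remaining part has norm $O(1/R)$ from $H^\alpha$ to $L^2$, by Schur's test. Hence \eqref{eq:energy} and \eqref{eq:conv} imply that $[\Lambda^\alpha,\phi]u_N\to[\Lambda^\alpha,\phi]u$ strongly in $L^2_{t,x}$. Weak lower semicontinuity now gives \eqref{eq:LEI}.

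It remains to check that $u$ is a Leray-Hopf solution. The energy inequality from $s=0$ follows from \eqref{eq:energy}. For almost every $s>0$, we take $\phi=\phi_1(x/R)\vartheta(t)$ in \eqref{eq:LEI}, with $\phi_1=1$ near the origin, and let $R\to\infty$. On $\T^3$ we simply take $\phi=\vartheta(t)$. The flux term is $O(1/R)$, since $|u|^3+|p||u|$ is integrable on $X\times(0,T)$. This gives the energy inequality for almost all $s<t$, and weak continuity extends it to all $t>s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
It is classical that $u$ is a Leray-Hopf solution. Let $\phi\ge0$. We test \eqref{eq:gal} with $T_\phi u_N$, and use the symmetry of $T_\phi$ and \eqref{eq:S}. This gives
\begin{equation}\label{eq:approx}
\int\mathcal D_\phi(u_N)\,\mathrm dt=\iint\frac{|u_N|^2}2\big(\partial_t\phi+u_N\cdot\nabla\phi\big)-\mathcal S(u_N)+\mathcal R_N(\phi)\,,
\end{equation}
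where
\[
\mathcal S(v)=\int-\frac12\ip v{S_{\partial_t\phi}v}+\ip{\nabla v-v\otimes v}{\nabla S_\phi v}\,\mathrm dt\,.
\]
The operator $\nabla S_\phi$ has order $0$ and a compactly supported kernel. So $\nabla S_\phi u_N\to\nabla S_\phi u$ strongly in $L^3_{t,x}$ by \eqref{eq:conv}, and $\mathcal S(u_N)\to\mathcal S(u)$.

To identify $\mathcal S(u)$, we test the limit equation with $S_\phi u$. This field has compact support and belongs to $L^3_tW^{1,3}_x$. Since $p\in L^{3/2}_{loc}$, we have locally $\partial_tu\in L^{3/2}_tW^{-1,3/2}_x$. The test is therefore justified by mollification in time. On divergence-free fields $S_\phi=T_\phi-\phi$ is symmetric, and $\dv S_\phi u=-u\cdot\nabla\phi$. Hence
\[
\mathcal S(u)=\iint p\dv S_\phi u=-\iint p\,u\cdot\nabla\phi\,.
\]
We now let $N\to\infty$ in \eqref{eq:approx}. Proposition~\ref{prop:domain} and weak lower semicontinuity give \eqref{eq:LEI}.
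\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:partial}]
A suitable weak solution satisfies $\mathcal P^{5-4\alpha}(\mathrm{Sing}(u))=0$. This is proved in \cite{CKN} for $\alpha=1$ in any open set. On $\R^3$ it is proved in \cite{TY} for $\frac34<\alpha<1$ and in \cite{CDM} for $1<\alpha<\frac54$. Theorems~\ref{thm:main1} and~\ref{thm:main2} allow us to apply these results.
\end{proof}

\begin{remark}
Both theorems remain true with a divergence-free force $f\in L^2_{loc}([0,\infty);L^2)$, once the work of $f$ is added to the energy inequalities. In Section~\ref{sec:flat} the force is included in $g$, and it adds $O(N^{-\alpha})$ to the defect. In Section~\ref{sec:domain} it is included in $F_N$. With a smooth force and $\alpha=1$, the singular set can be nonempty \cite{OAI,LR}.
\end{remark}

\end{document}
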